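\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{deflemma}[definition]{Definition-Lemma}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\me}{\widetilde{\alpha}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
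\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Subadjunction and Bernstein polynomials\\ for centers of minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kawamata's subadjunction theorem for the centers of minimal exponent of a hypersurface, with no restriction on the size of the exponent. In particular, minimal centers are of klt type. We also give a precise inversion: for large $N$, the minimal exponent of $f+g^N$ is computed by the log canonical threshold of $g$ on the minimal center of $f$.
\end{abstract}

\section{Introduction}

The purpose of this note is to extend subadjunction from the log canonical threshold to the minimal exponent. If $D$ is a singular hypersurface in a smooth variety $X$, with local equation $f$ and Bernstein polynomial $b_f(s)$, its minimal exponent $\alpha$ is the negative of the largest root of $b_f(s)/(s+1)$. The log canonical threshold of $D$ is $\min(\alpha,1)$, see \cite{Ko}. For $\alpha<1$, Kawamata's theorem (\cite{Ka98}, see also \cite{FG}) has two parts. A minimal log canonical center $Y$ of $(X,\alpha D)$ is normal with rational singularities. More strongly, the restriction of $K_X+\alpha D$ to $Y$ is, up to an arbitrarily small ample divisor, the log canonical class of a klt pair.

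Schnell and Yang (\cite{SY}) defined centers for every value of $\alpha$, and proved the first part for them. We prove the second. The classical argument is not available when $\alpha>1$. The pair $(X,\alpha D)$ is then not log canonical, and it is not even known whether $\alpha$ is computed by a divisor of a given log resolution (see \cite{CM}). So there is no fibration to which the canonical bundle formula could be applied. We use instead the Gau\ss-Manin connection of the transversal singularities along $Y$. Its residues define a boundary $B$, and its first Hodge bundle defines a moduli part $M$. We show that $(Y,B+M)$ is a generalized klt pair in the sense of \cite{BZ}, with log canonical class $(K_X+\alpha D)_{|Y}$. A center which is not minimal gives a generalized log canonical pair in the same way.

Several restrictions on singular loci follow. A minimal center is always of klt type. For a hypersurface of degree $d$ in $\dP^n$ with $\alpha<(n+1)/d$ it is of Fano type, hence rationally connected.

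Finally, the log canonical thresholds of this pair can be read off from Bernstein polynomials on $X$. If $g$ vanishes at a point of $Y$ and $N$ is large, then adding $g^N$ to $f$ raises the minimal exponent at this point by exactly $\lct(Y,B+M;g)/N$. The functions $f+g^N$ go back to Iomdin (\cite{Io}). Their spectrum is the subject of Steenbrink's conjecture, which was proved in \cite{Sa91b} and lifted to the motivic level in \cite{GLM}, in terms of iterated vanishing cycles. We need only the resulting formula for Euler characteristics, and we make no assumption on the dimension of the singular locus. The other tools taken from the literature are Saito's description of the first Hodge piece of a Hodge module and the semipositivity theorem of Fujita and Kawamata.

\section{Vanishing cycles and centers of minimal exponent}

In this section we fix our conventions on $V$-filtrations, state the results on Hodge modules that will be used, and recall from \cite{SY} how the centers are defined.

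Throughout, $X$ is a smooth quasi-projective complex variety, and $D$ is an effective divisor which is singular as a scheme. All $\cD$-modules are algebraic left modules. We start with a formal remark.

\begin{deflemma}\label{dl:formal}
Let $\cK$ be a $\cD_X$-module with an endomorphism $\vartheta$, and let $U^\bullet$ be an exhaustive decreasing filtration by $\vartheta$-stable submodules, indexed by $\frac1N\dZ$. We say that $U$ has a Bernstein polynomial if there is $b\neq0$ with rational roots such that $b(\vartheta+k)\gr_U^k\cK=0$ for all $k$.
\begin{enumerate}
\item In this case, the generalized eigenspace of $\vartheta$ on $U^k/U^l$ for the eigenvalue $-\lambda$ does not depend on $k\ll0\ll l$. We denote it by $\cK_\lambda(U)$. It has a finite filtration whose quotients are the generalized eigenspaces $(\gr^k_U\cK)_\lambda$. Every section $m$ has components $m_\lambda\in\cK_\lambda(U)$. The order of $m$ at $x\in X$ is the least $\lambda$ such that the germ of $m_\lambda$ at $x$ is not zero.
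\item If $U'$ is a second such filtration, with $U'^k\subset U^k$ for all $k\in\dZ$, there are surjections $\cK_\lambda(U')\to\cK_\lambda(U)$ which respect components.
\end{enumerate}
\end{deflemma}
\begin{proof}
A given eigenvalue occurs on only finitely many $\gr_U^k\cK$, which gives the first point. The maps in the second point are induced by the inclusions. They are onto because $U'$ is exhaustive.
\end{proof}

If $U$ is a good $V$-filtration, then $\cK_\lambda(U)=\gr_V^\lambda\cK$ for the canonical filtration of Kashiwara and Malgrange, and the order of $m$ is the largest $\lambda$ with $m\in V^\lambda\cK$.

\begin{deflemma}[{\cite{Sa94}}]\label{dl:micro}
Let $f\in\cO_X$ be non-constant. Put $s=\tau\partial_\tau$ and
$$
A=\cD_X[\tau,\tau^{-1}]\langle s\rangle,\qquad A^{\geq k}=\tau^{-k}\cD_X[\tau^{-1}]\langle s\rangle,\qquad
\cB_f=\cO_X[\tau,\tau^{-1}]e^{\tau f}.
$$
\begin{enumerate}
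\item The minimal polynomial of $s$ on $P_f:=A^{\geq0}e^{\tau f}/A^{\geq1}e^{\tau f}$ is $b_f(s)/(s+1)$. Hence the filtration $A^{\geq k}e^{\tau f}$ of $\cB_f$ has a Bernstein polynomial for $\vartheta=s$. The order of $e^{\tau f}$ at $x$ is the minimal exponent $\me_x(f)$.
\item Let $V$ be the associated canonical filtration, and put $F_k\cB_f=\bigoplus_{j\leq k}\cO_X\tau^je^{\tau f}$. For $k\in\dZ$, the filtered modules $\bigoplus_{k<\lambda<k+1}\gr_V^\lambda\cB_f$ and $\gr_V^k\cB_f$ underlie, up to a shift of $F$, the non-unipotent and the unipotent part of the mixed Hodge module of vanishing cycles of $f$. Up to a shift, the weight filtration on $\gr_V^\lambda\cB_f$ is the monodromy filtration $W$ of $s+\lambda$, which we center at zero.
\end{enumerate}
\end{deflemma}

Let $\alpha$ be the least value of $\me_x$ on $D$. On an open set where $D$ has an equation $f$, put
$$
\Phi:=\gr_V^\alpha\cB_f,\qquad e:=[e^{\tau f}]\in\Phi.
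$$
Since $F_{-1}\cB_f\subset V^{\alpha+1}\cB_f$, we have
\begin{equation}\label{eq:cyclic}
F_{-1}\Phi=0,\qquad F_0\Phi=\cO_X\cdot e .
\end{equation}
For the same reason $F_{-1}$ vanishes on the whole mixed Hodge module in which $\Phi$ occurs as a summand in definition-lemma \ref{dl:micro}.

The graded pieces of $A^{\geq k}e^{\tau f}$ are the modules $\tau^{-k}P_f$, and $(P_f)_\lambda=0$ for $\lambda<\alpha$. Definition-lemma \ref{dl:formal} therefore gives
\begin{equation}\label{eq:P}
(P_f)_\alpha\subset\Phi,\qquad [P_f]=\sum_{0<\lambda\leq1}[\gr_V^\lambda\cB_f],
\end{equation}
the equality being in the Grothendieck group of holonomic modules.

Below, a \emph{Hodge module} means an eigenspace of an automorphism of finite order of a graded polarizable rational mixed Hodge module on which $F_{-1}=0$. Morphisms of Hodge modules are strict for $F$, and pure Hodge modules are direct sums of modules with strict support (\cite{Sa88}, \cite{Sa90}).

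For $g\in\cO_X$ and a $\cD_X$-module $\cK$, let $\cK_g=\cK[\partial_w]\delta(w-g)$ be the direct image under the graph embedding, and put $r=-\partial_ww$. If $\cK$ is a Hodge module, we write $v_{g,x}(\sigma)$ for the order at $x$ of $\sigma\delta(w-g)$ along $w=0$, taken with $\vartheta=r$. Thus $v_{g,x}(1)=\lct_x(g)$ for $\cK=\cO_X$. The Hodge filtration of $\cK_g$ starts with $F_0\cK_g=F_0\cK\cdot\delta(w-g)$.

We also need orders along divisors. Let $\cH$ be a flat bundle with regular singularities and quasi-unipotent local monodromies, defined on a dense open subset of a smooth variety $Y'$. For a rational section $\sigma$ and a prime divisor $E\subset Y'$, let $\ord_E(\sigma)$ be the largest $\gamma$ such that $\sigma$ belongs, at the generic point of $E$, to the Deligne lattice with residue eigenvalues in $[\gamma,\gamma+1)$. For sections of $\omega_{Y'}\otimes\cH$ we use a local generator of $\omega_{Y'}$.

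\begin{proposition}\label{prop:saito}
\begin{enumerate}
\item \textup{(\cite[sections 3.2 and 5.1]{Sa88})} If $\cK$ is a Hodge module, then $v_{g,x}\geq0$ on $F_0\cK$. For $\gamma\in[0,1]$, the functor $\cK\mapsto F_0\gr_V^\gamma\cK_g$ is exact.
\item \textup{(\cite{Sa91a})} Let $\cS$ be a pure Hodge module with strict support $Y$ and $F_0\cS\neq0$. On a smooth dense open subset $Y^\circ$ it is given by a flat bundle $\cH$, with smallest non-zero Hodge subbundle $\cL$. Let $\pi:Y'\to Y$ be a projective resolution, which is an isomorphism over $Y^\circ$ and for which $Y'\setminus Y^\circ$ is a simple normal crossing divisor. Then $\omega_X\otimes F_0\cS$ is the direct image under $\pi$ of the sheaf of rational sections $\sigma$ of $\omega_{Y'}\otimes\cL$ with $\ord_E(\sigma)>-1$ for all $E$.
\item \textup{(\cite{Ka81}, \cite{FFS})} Suppose that $\cL$ has rank one, and let $\sigma\neq0$ be a rational section. On a smooth projective compactification of $Y^\circ$ with simple normal crossing boundary, the $\dQ$-divisor $\sum_E\ord_E(\sigma)E$ is nef. It is compatible with pull-back to other such compactifications, also after shrinking $Y^\circ$.
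\end{enumerate}
\end{proposition}

The third point is usually stated for the smallest Hodge bundle of a variation with unipotent local monodromies. Our form follows by taking a Kawamata covering and a direct summand. We call $Y'$ as in the second point a \emph{good model} of $Y$. Since $Y^\circ$ may be shrunk, every prime divisor over $Y$ lies on a good model.

The next lemma is the comparison of \cite{BS} between multiplier ideals and the $V$-filtration, with coefficients in $\cS$. The argument is the same as in loc.cit. We trivialize $\omega_X$ near $x$.

\begin{lemma}\label{lem:order}
Let $\cS$ be as above, let $x\in Y$, and suppose that $g(x)=0$ and $g_{|Y}\neq0$. For $0\neq\sigma\in F_0\cS$ we have
$$
v_{g,x}(\sigma)=\min_E\frac{1+\ord_E(\sigma)}{\ord_E(g)},
$$
where $E$ runs over the prime divisors over $Y$ with $x\in\pi(E)$ and $\ord_E(g)>0$. The minimum is attained on any good model for which $g$ is invertible on $Y^\circ$.
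\end{lemma}
\begin{proof}
Take such a model, and let $\cS'$ be the pure Hodge module with strict support $Y'$ which extends $\cH$. Then $\cS$ is a direct summand of $\cH^0\pi_+\cS'$, with the same first Hodge piece. Projective direct images are strict for the pair of filtrations $(F,V)$, see \cite[3.3.17 and section 5.3]{Sa88}. Hence, in terms of right modules, the first Hodge piece of $V^\gamma\cS_g$ is the direct image of that of $V^\gamma\cS'_g$. So $v_{g,x}(\sigma)$ is the least order of $\sigma$ at a point of $\pi^{-1}(x)$.

At such a point we choose analytic coordinates, adapted to the boundary, with $g=\prod z_i^{n_i}$. The order can be computed in the meromorphic extension of $\cH$, which contains $\cS'$. There $\sigma$ is a holomorphic linear combination of sections killed by powers of the operators $z_i\partial_{z_i}-b_i$, with $b_i\geq\ord_{z_i=0}(\sigma)$. Applying $\prod\partial_{z_i}^{n_i}$ shows that the Bernstein polynomial of such a section has its roots among the numbers $-(b_i+k)/n_i$ with $1\leq k\leq n_i$. This gives the inequality ``$\geq$''.

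Conversely, let $E=\{z=0\}$ near a general point, with $g=z^n$ and $b=\ord_E(\sigma)$. The pairing of $\sigma$ with a suitable flat section of the dual bundle has a non-zero leading term $z^b(\log z)^k$. Its integral against $g^sdz$ over a short segment starting at $z=0$ has its largest pole at $s=-(b+1)/n$. Integration by parts shows that this number is a root of the Bernstein polynomial of $\sigma$. The order is thus at most $(b+1)/n$ at general points of $E$, and hence at all points of $E$.
\end{proof}

\begin{deflemma}[{\cite{SY}}]\label{dl:center}
Suppose that $\me_x=\alpha$, and let $l$ be the least integer such that $e\in W_l\Phi$ near $x$. Exactly one summand $\cS$ with strict support of $\gr_l^W\Phi$ satisfies $(F_0\cS)_x\neq0$. Its support $Y$ is called the minimal center at $x$. Near $x$, the $\cO_Y$-module $F_0\cS$ is free, generated by the image of $e$. A closed subvariety is called a center if it is the minimal center at one of its points.
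\end{deflemma}
\begin{proof}
By \eqref{eq:cyclic}, $(F_0\gr_l^W\Phi)_x$ is a non-zero cyclic module over a local ring, so it is indecomposable. By proposition \ref{prop:saito}, $F_0\cS$ is a torsion free $\cO_Y$-module.
\end{proof}

A center is minimal on a dense open subset. The centers attached to the largest value of $l$ are minimal at all of their points. They are the connected components of the center of minimal exponent of \cite{SY}. The following lemma, which expresses the twisting used in loc.cit., shows that centers do not depend on the equation of $D$.

\begin{lemma}\label{lem:unit}
If $f$ is replaced by $uf$, with $u$ invertible, then $(\gr^W\Phi,F)$ is tensored with the rank one connection $\cO_Xu^{-\alpha}$, and the class of $e$ becomes $u^{-\alpha}\otimes e$.
\end{lemma}
\begin{proof}
The $\cO_X$-linear map $\tau^ke^{\tau uf}\mapsto u^{-k}\tau^ke^{\tau f}$ commutes with $s$, and turns the action of a vector field $\xi$ into that of $\xi+u^{-1}\xi(u)s$. It therefore respects $F$, $V$ and $W$. On $\gr^W\Phi$ we have $s=-\alpha$.
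\end{proof}

\section{Subadjunction and Bernstein polynomials}

We now attach a boundary and a moduli part to a center, and prove the adjunction formula. We then show that the thresholds of the resulting pair govern the Bernstein polynomials of the functions $f+g^N$.

Let $Y$ be a center, with $\cS$, $\cH$ and $\cL$ as above, and choose $Y^\circ$ inside the locus where $Y$ is minimal. By definition-lemma \ref{dl:center}, $\cL$ has rank one. If $dx$ is a local generator of $\omega_X$, the image $\eta$ of $dx\otimes e$ generates $\omega_{Y^\circ}\otimes\cL$.

\begin{definition}\label{def:pair}
For a prime divisor $E$ over $Y$, put $a(E):=1+\ord_E(\eta)$, where $f$ and $dx$ are chosen near the generic point of the image of $E$ in $X$. On a good model $Y'$, the boundary and the moduli part are
$$
B_{Y'}:=\sum_E(1-a(E))E,\qquad M_{Y'}:=\sum_E\ord_E(\sigma)E .
$$
Here $\sigma\neq 0$ is a fixed rational section of the bundle $\cL$ attached to a fixed equation of $D$ near the generic point of $Y$. We write $B$ and $M$ for their direct images on the normalization $Y^\nu$.
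\end{definition}

By lemma \ref{lem:unit}, $a(E)$ is independent of the choices, and $M_{Y'}$ is well defined up to $\dQ$-linear equivalence.

\begin{theorem}\label{theo:sub}
Let $Y$ be a center of $D$.
\begin{enumerate}
\item The divisors $M_{Y'}$ are compatible with pull-back and extend to nef divisors on suitable projective compactifications. We have
$$
K_{Y'}+B_{Y'}+M_{Y'}\sim_{\dQ}\pi^*\big((K_X+\alpha D)_{|Y}\big).
$$
\item The divisor $B$ is effective, and $a(E)\geq0$ for all $E$. In other words, $(Y^\nu,B+M)$ is a generalized log canonical pair, with log discrepancies $a(E)$.
\item On the open set where $Y$ is minimal, it is normal and the pair is generalized klt, that is, $a(E)>0$ for all $E$.
\end{enumerate}
\end{theorem}
\begin{proof}
\begin{enumerate}
\item The assertions on $M_{Y'}$ are the last part of proposition \ref{prop:saito}. Choose a rational volume form $\Omega$ on $X$ and a rational function $f_0$ with $\Div(f_0)=D-D_0$, such that $Y$ lies in the support of neither $\Div(\Omega)$ nor $D_0$. They define a rational section $\eta_0=\xi\otimes\sigma$ of $\omega_{Y'}\otimes\cL$. Locally $\Omega=v\,dx$ and $f_0=uf$, where $u$ and $v$ are invertible at the generic point of $Y$. Lemma \ref{lem:unit} gives
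$$
\ord_E(\xi)+\ord_E(\sigma)=\ord_E(\eta)+\ord_E(v)-\alpha\ord_E(u).
$$
Summing over $E$, we find $\Div(\xi)+M_{Y'}=-B_{Y'}+\pi^*(\Div(\Omega)+\alpha D_0)$.

\item We may assume that $X$ is affine and that $f$ and $dx$ are global. The sheaf $F_0\cS$ is a quotient of $F_0W_l\Phi\subset\cO_Xe$. Hence $\omega_X\otimes F_0\cS=\cI\cdot\eta$ for an ideal $\cI\subset\cO_Y$. A rational function $\varphi$ satisfies $\ord_E(\varphi\eta)>-1$ if and only if $\ord_E(\varphi)\geq-\lceil a(E)-1\rceil$. So proposition \ref{prop:saito} reads
\begin{equation}\label{eq:push}
\pi_*\cO_{Y'}(\lceil-B_{Y'}\rceil)=\cI\subset\cO_Y,
\end{equation}
as subsheaves of the function field. The map $Y'\to Y^\nu$ is an isomorphism over the generic point of any prime divisor $E\subset Y^\nu$, and $Y^\nu\to Y$ is finite. Thus \eqref{eq:push} forces $a(E)\leq1$ for these $E$, which means $B\geq0$.

The support of $F_0\Phi/F_0W_l\Phi$ does not contain $Y$. Choose a function $g$ which annihilates this sheaf, with $g_{|Y}\neq0$. Then $ge\in F_0W_l\Phi$, so $g_{|Y}\in\cI$. If $\ord_E(g)=0$, this already gives $a(E)>0$.

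Now let $\ord_E(g)>0$ and $x\in\pi(E)$. By proposition \ref{prop:saito} we have $v_{g,x}(e)\geq0$, and therefore $v_{g,x}(ge)\geq1$. Morphisms are strict for the $V$-filtration, so the same bound holds in the submodule $W_l\Phi$ and in its quotient $\cS$. Lemma \ref{lem:order} yields $a(E)+\ord_E(g)\geq\ord_E(g)$, that is, $a(E)\geq0$.

\item Where $Y$ is minimal we have $\cI=\cO_Y$. By \eqref{eq:push}, $1$ is then a section of $\cO_{Y'}(\lceil-B_{Y'}\rceil)$, so that $a(E)>0$ for all $E$. Moreover $\pi_*\cO_{Y'}\subset\cO_Y$, which recovers the normality proved in \cite{SY}.
\end{enumerate}
\end{proof}

Let $Y$ be the minimal center at $x$, and let $g\in\cO_X$ vanish at $x$. The log canonical threshold of $g$ on the generalized pair is
$$
\lct_x(Y,B+M;g):=\min\left\{\frac{a(E)}{\ord_E(g)}\ \Big|\ x\in\pi(E),\ \ord_E(g)>0\right\},
$$
and we define it to be zero if $g_{|Y}=0$. Since $B\geq0$, it lies in $[0,1]$. Every singular point $x$ of $D$ has a minimal center, once $X$ is replaced by a neighbourhood on which $\alpha=\me_x(f)$. Our second main result is the following inversion of subadjunction.

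\begin{theorem}\label{theo:inv}
Let $x$ be a singular point of $\{f=0\}$, let $Y$ be the minimal center at $x$, and let $g\in\cO_X$ vanish at $x$. For all sufficiently large $N$,
$$
\me_x(f+g^N)=\me_x(f)+\frac{\lct_x(Y,B+M;g)}{N}.
$$
\end{theorem}

The proof needs two lemmas. Write $c=\lct_x(Y,B+M;g)$. The first lemma says that the order of $e$ in all of $\Phi$ is seen on the minimal center.

\begin{lemma}\label{lem:c}
We have $v_{g,x}(e)=c$.
\end{lemma}
\begin{proof}
The image of $e$ in $\cS$ has order $c$. This is lemma \ref{lem:order} if $g_{|Y}\neq0$. If $g_{|Y}=0$, then this image times $\delta(w-g)$ is killed by $w$, and has order zero.

The order $c'$ of $e$ can be computed in $W_l\Phi$, so $0\leq c'\leq c$. Suppose that $c'<c$, and let $\cK$ be the kernel of $W_l\Phi\to\cS$. We work near $x$. As $F_0\cS$ is generated by the image of $e$, we have $F_0\gr_V^{c'}\cS_g=0$. By the exactness in proposition \ref{prop:saito}, there is $\kappa\in F_0\cK$ with $v_{g,x}(e-\kappa)>c'$. By \eqref{eq:cyclic}, $\kappa=ue$ for a function $u$, and $u$ vanishes on $Y$ because $\kappa$ maps to zero in $\cS$. Thus $1-u$ is invertible at $x$, and $v_{g,x}(e)>c'$, a contradiction.
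\end{proof}

From now on $X$ is affine, and we identify sheaves with their global sections. Put $R=A[w]\langle\partial_w\rangle$. This ring is bigraded, with $\tau^{-1}$ in degree $(1,0)$, $w$ in degree $(0,1)$, $\partial_w$ in degree $(0,-1)$, and $\cD_X$ and $s$ in degree zero. The \emph{$N$-weight} of an element of degree $(i,j)$ is $i+j/N$. For a subspace $I\subset R$, let $\ini_N(I)$ be the span of the parts of least $N$-weight of its elements. Define $\ini_{\rm lex}(I)$ in the same way, using the lexicographic order. The next lemma is standard for the Weyl algebra, see \cite[section 2.1]{SST}.

\begin{lemma}\label{lem:groebner}
If $I\subset R$ is a left ideal, then $\ini_N(I)=\ini_{\rm lex}(I)$ for $N\gg0$.
\end{lemma}
\begin{proof}
Choose finitely many generators of the algebra $\cO_X$ and of the module of vector fields. Give length one to the former and to $\tau^{\pm1}$ and $w$. Give one large length to the latter and to $s$ and $\partial_w$. This defines a filtration $\Gamma_\bullet R$ by finite-dimensional bigraded subspaces. Its graded ring is commutative and finitely generated, so its Rees ring is noetherian.

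Put $I_d=I\cap\Gamma_dR$. The left ideal $\bigoplus_d\ini_{\rm lex}(I_d)$ of the Rees ring is generated by the lexicographic initial parts of finitely many elements. For $N\gg0$ these are also their parts of least $N$-weight. Hence $\ini_{\rm lex}(I_d)\subset\ini_N(I_d)$ for all $d$. Both spaces have the dimension of $I_d$, so they are equal. Now take the union over $d$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:inv}]
We shrink $X$ so that $\alpha=\me_x(f)$, and so that the order of $e$ along $g$ is at least $c$ at every point. This is possible by lemma \ref{lem:c}. Put $h=f+g^N$, with $N\geq2$. We shall twist a Bernstein equation by an exponential and pass to the top de Rham cohomology. The same device is used, for a linear form, in \cite[section 3]{Se}.

\medskip\noindent
\emph{Step 1: a Bernstein polynomial for the $N$-weight.}
Consider the $R$-module $\cG=(\cB_f)_g$. It is generated by $m=e^{\tau f}\delta(w-g)$. Let $I$ be the annihilator of $m$, and let $U^k\cG$ be obtained by applying to $m$ the operators of $N$-weight at least $k$. For $N\gg0$, lemma \ref{lem:groebner} gives
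$$
Q:=\gr_U\cG=R/\ini_{\rm lex}(I).
$$
The right hand side can be computed in two stages. The first grading of $R$ induces the filtration $(A^{\geq k}e^{\tau f})_g$ of $\cG$, with graded module $(P_f)_g[\tau,\tau^{-1}]$. The second grading induces a $V$-filtration of $(P_f)_g$ along $w=0$. It is good, because $s$ satisfies a polynomial equation on $P_f$. Let $T$ be its graded module. Then
$$
Q=T[\tau,\tau^{-1}],\qquad T=\bigoplus_{\gamma\in\dQ}T_\gamma,\qquad [T_\gamma]=[\gr_V^\gamma(P_f)_g],
$$
where $T_\gamma$ is the generalized eigenspace of $r$ for the eigenvalue $-\gamma$.

The class of $m$ in $T$ is a finite sum of non-zero components $m_{\beta,\gamma}$, on which $s+\beta$ and $r+\gamma$ are nilpotent. These do not depend on $N$, and always $\beta\geq\alpha$. By the inclusion in \eqref{eq:P} and lemma \ref{lem:c}, the least $\gamma$ which occurs with $\beta=\alpha$ is $c$, and the germ of $m_{\alpha,c}$ at $x$ is not zero. So for $N\gg0$, all the other components satisfy
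$$
\beta+\gamma/N>\lambda_0:=\alpha+c/N .
$$
Put $\vartheta=s+r/N$. An operator $\rho$ of $N$-weight $k$ satisfies $\vartheta\rho=\rho(\vartheta-k)$. It follows that $U$ has a Bernstein polynomial for $\vartheta$, and that
\begin{equation}\label{eq:bound}
(\gr_U^k\cG)_\lambda=0\quad\text{for }\lambda<\lambda_0+k .
\end{equation}

\medskip\noindent
\emph{Step 2: twisting by $e^{\tau w^N}$.}
We define a second action of $R$ on $\cG$ by replacing $\partial_w$ and $s$ with
$$
\partial'=\partial_w+N\tau w^{N-1},\qquad s'=s+\tau w^N .
$$
Then $wm=gm$, $s'm=\tau hm$, and $\xi m=(\tau\xi(h)-\xi(g)\partial')m$ for a vector field $\xi$ on $X$. The elements $\partial'^jm$ form a basis of $\cG$ over $\cO_X[\tau,\tau^{-1}]$. Hence the twisted module is $(\cB_h)_g$, and
$$
\cB_h=\cG/\partial'\cG,
$$
with $m$ mapping to $e^{\tau h}$. The operators $\partial'$ and $s'$ are homogeneous for the $N$-weight, of weights $-1/N$ and $0$. Moreover
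$$
s'-\tfrac1N\partial'w=s-\tfrac1N\partial_ww=\vartheta .
$$
So $\vartheta$ induces the operator $s$ of $\cB_h$. The image filtration $U^\bullet\cB_h$ has a Bernstein polynomial, and $A^{\geq k}e^{\tau h}\subset U^k\cB_h$.

We compute its graded module. Put $C=\bigoplus_{-1<\gamma\leq N-1}T_\gamma[\tau,\tau^{-1}]$. We claim that $\partial'$ is injective on $Q$ and that
\begin{equation}\label{eq:coker}
Q=C\oplus\partial'Q .
\end{equation}
The map $w^{N-1}:T_\gamma\to T_{\gamma+N-1}$ is bijective for $\gamma>0$, and $\partial_w:T_\gamma\to T_{\gamma-1}$ is bijective for $\gamma\leq0$. Modulo $\partial'Q$ we can therefore lower an index $>N-1$ by $N$, and raise an index $\leq-1$ by $N$. This shows that $Q=C+\partial'Q$.

Now let $0\neq q\in Q$. If the largest index $\gamma$ occurring in $q$ is positive, then $\partial'q$ has a non-zero component of index $\gamma+N-1>N-1$. Otherwise the least index $\gamma$ is $\leq0$, and $\partial'q$ has a non-zero component of index $\gamma-1\leq-1$. In both cases $\partial'q\notin C$, which proves the claim.

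Being injective on $Q$, the map $\partial'$ is strict for $U$. Hence $\gr_U\cB_h=Q/\partial'Q\cong C$, compatibly with $\cD_X$, $\tau$ and $\vartheta$. Since $0\leq c\leq1$, the element $m_{\alpha,c}$ lies in $C$. Together with \eqref{eq:bound}, this shows that the order of $e^{\tau h}$ at $x$ \emph{with respect to $U$} is $\lambda_0$.

\medskip\noindent
\emph{Step 3: comparison with the $V$-filtration.}
Definition-lemma \ref{dl:formal} provides surjections
\begin{equation}\label{eq:surj}
\gr_V^\lambda\cB_h\longrightarrow(\cB_h)_\lambda(U)
\end{equation}
which respect components. It remains to show that they are injective near $x$. Multiplying by powers of $\tau$, we may restrict to $0<\lambda\leq1$.

For a holonomic module $\cK$, let $\chi(\cK)$ be the pointwise Euler characteristic of its analytic de Rham complex, normalized by $\chi(\cO_X)=1$. This constructible function is additive, and it vanishes identically only if $\cK=0$. The function attached to the vanishing cycles of $f$ is $\mu_f$, where $\mu_f(y)$ is one minus the Euler characteristic of the Milnor fibre if $f(y)=0$, and is zero otherwise. Thus the sources of \eqref{eq:surj} contribute $\mu_h$ in total, and $\chi(P_f)=\mu_f$ by \eqref{eq:P}.

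By \eqref{eq:coker}, the classes of the targets add up to $\sum_{-1<\gamma\leq N-1}[\gr_V^\gamma(P_f)_g]$. This is the class of the vanishing cycles of $P_f$ along $g$, plus $N-1$ times that of its nearby cycles. It is supported on $\{g=0\}$, where its Euler characteristic is
$$
(\mu_f-\psi_g\mu_f)-(N-1)\psi_g\mu_f=\mu_f-N\psi_g\mu_f .
$$
Here $\psi_g$ denotes integration over the Milnor fibre of $g$ with respect to the Euler characteristic. On the other hand, for $N\gg0$ the generalized formula of Iomdin states that
$$
\mu_{f+g^N}=\mu_f-N\psi_g\mu_f\qquad\text{on }\{f=g=0\}.
$$
It is obtained by taking Euler characteristics in \cite[theorem 5.7]{GLM}. At the remaining points of $\{g=0\}$ both sides vanish.

Finally, $\mu_h$ vanishes off $\{g=0\}$ near $x$. Indeed, the critical values of $(f,g):X\to\dC^2$ lie on a fixed plane curve. For $N\gg0$ this curve meets $\{t_1+t_2^N=0\}$ in a finite set, and the singular points of $\{h=0\}$ are mapped to this set. Those close to $x$ are therefore mapped to the origin.

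So the direct sum of the kernels of \eqref{eq:surj} has Euler characteristic zero near $x$, and vanishes there. We conclude that $\me_x(h)=\lambda_0$.
\end{proof}

\section{Consequences and examples}

We first return from generalized pairs to ordinary ones, by the perturbation argument of \cite{Ka98}. This gives subadjunction in its classical form.

\begin{corollary}\label{cor:klt}
Let $Y$ be a center which is minimal at all of its points, and let $H$ be an ample $\dQ$-divisor on $Y$. There is an effective $\dQ$-divisor $\Delta$ such that $(Y,\Delta)$ is klt and
$$
K_Y+\Delta\sim_{\dQ}(K_X+\alpha D)_{|Y}+H .
$$
In particular, every connected component of the center of minimal exponent is of klt type.
\end{corollary}
\begin{proof}
Choose a projective compactification of $Y$ to which $H$ extends as an ample class, and a resolution of it which compactifies a good model $Y'$, with normal crossing boundary. On this resolution $M_{Y'}+\pi^*H$ is nef and big. Hence there is an effective $\dQ$-divisor $G$ such that $M_{Y'}+\pi^*H-G/k$ is ample for all $k\geq1$.

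By theorem \ref{theo:sub}, the normal crossing divisor $B_{Y'}$ has coefficients less than one. Take $k\gg0$, and a general effective $\dQ$-divisor $G'$ with small coefficients in the above ample class. Then $\Delta'=B_{Y'}+G/k+G'$ has only positive log discrepancies on $Y'$, and $K_{Y'}+\Delta'$ is $\dQ$-linearly equivalent to the pull-back of $(K_X+\alpha D)_{|Y}+H$. The divisor $\Delta=\pi_*\Delta'$ is effective because $B$ is, and $K_{Y'}+\Delta'=\pi^*(K_Y+\Delta)$.
\end{proof}

\begin{corollary}\label{cor:fano}
Let $D\subset\dP^n$ have degree $d$, and let $Y$ be a center which is minimal at all of its points. If $\alpha<(n+1)/d$, then $Y$ is of Fano type, and in particular rationally connected.
\end{corollary}
\begin{proof}
If $H$ is a small multiple of the hyperplane class, then $-(K_Y+\Delta)$ is ample. Rational connectedness follows from \cite{Zh}.
\end{proof}

Theorem \ref{theo:inv} gives a description of the center and of its boundary in which Hodge theory does not appear.

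\begin{corollary}
In the situation of theorem \ref{theo:inv}, the sequence $N\big(\me_x(f+g^N)-\me_x(f)\big)$ is eventually constant. Its limit depends only on $g_{|Y}$, and is zero if and only if $g_{|Y}=0$. If $x$ is a general point of a prime divisor $E\subset Y$ and $g_{|Y}$ is a local equation of $E$, then the coefficient of $E$ in $B$ is one minus this limit.
\end{corollary}
\begin{proof}
The limit is $\lct_x(Y,B+M;g)$. It is positive for $g_{|Y}\neq0$ by theorem \ref{theo:sub}. Near a general point of $E$ a good model is isomorphic to $Y$, so the threshold is $a(E)$ by lemma \ref{lem:order}.
\end{proof}

\noindent\textbf{Examples of centers:} Table \ref{tab} lists some projective hypersurfaces. The last column gives $K_Y+B$ as a multiple of the hyperplane class.

\begin{table}[h]
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
f & \alpha & Y & B & K_Y+B\\ \hline
\text{determinant of size } k\geq3 & 2 & \text{corank}\geq2 & 0 & -k(k-2)\\
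\text{symmetric determinant of size } k\geq3 & 3/2 & \text{corank}\geq2 & 0 & -k(k-2)/2\\
\text{Pfaffian of size } 2k\geq6 & 3 & \text{corank}\geq4 & 0 & -2k(k-2)\\
\text{Cartan cubic in } \dP^{26} & 5 & \text{Cayley plane} & 0 & -12\\
\sum_{i=1}^k t_ix_i^d,\ \ k,d\geq2 & k/d & \{x=0\} & \frac1d\sum_i\{t_i=0\} & -k+k/d
\end{array}
$$
\caption{Subadjunction for some projective hypersurfaces}
\label{tab}
\end{table}

In each case $-\alpha$ is a simple root of $b_f(s)/(s+1)$. This is classical for the first four rows (see \cite{Ki}), and follows from the Thom-Sebastiani theorem of \cite{Sa94} for the last. Hence $(s+\alpha)e=0$, and $e\in W_0\Phi$. At a general singular point the transversal singularity is isolated and homogeneous, so $\Phi=\gr_0^W\Phi$ there. The irreducible singular locus is therefore the minimal center at all of its points.

In the first four rows the transversal singularity is a node, outside a subset of codimension at least two of $Y$. Thus $\cH$ has rank one and finite monodromy, $B=0$, and $M$ is torsion. Theorem \ref{theo:sub} then gives back the known canonical classes of these varieties. In the last row, the substitution $x_i\mapsto t_i^{-1/d}x_i$ shows that, on the affine cone, $\eta$ is $\prod t_i^{-1/d}\,dt$ times a flat section.

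To illustrate theorem \ref{theo:inv}, let $f$ be the determinant on the space of symmetric $3\times3$ matrices. Then $Y$ is the image of the map $v\mapsto vv^t$ from $\dC^3$, which is \'etale outside the origin. For every polynomial $g$ with $g(0)=0$ and $g_{|Y}\neq0$, we obtain
$$
\me_0(\det+g^N)=\frac32+\frac{\lct_0\big(\dC^3;g(vv^t)\big)}{N}\qquad\text{for }N\gg0 .
$$

\medskip

We end with a question on the moduli part. For log canonical centers, the ample divisor $H$ in corollary \ref{cor:klt} can be omitted (\cite{FG}), and the moduli part of the canonical bundle formula is known to be semiample (\cite{BFMT}). Our argument only shows that $M_{Y'}$ is nef.

\begin{conjecture}
For every center $Y$ of a divisor on a smooth projective variety, the moduli part $M_{Y'}$ is semiample.
\end{conjecture}

\noindent\textbf{Remark:} The conjecture would allow $H=0$ in corollary \ref{cor:klt} for projective $X$. Notice also that theorem \ref{theo:inv} expresses the increment of the minimal exponent by a log discrepancy over $Y$, not over $X$. The question recalled in \cite{CM}, whether $\alpha$ itself is computed by a divisor of a given log resolution of $(X,D)$, is not decided here.

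\end{document}
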